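\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\F{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\K{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\R{{\mathcal R}}
\def\U{{\mathcal U}}
\def\lie{{\mathfrak g}}
\def\1{{\mathbf 1}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\dG{d\Gamma}
\def\gym{g_{\mathrm{YM}}}
\def\dom{{\mathrm{Dom}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Energy bounds, locality and mass gap\\ in two-dimensional QCD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
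Two-dimensional quantum chromodynamics is usually defined by its Hamiltonian on a light front, and studied by compactifying the light front to a circle. Neither the existence of the continuum limit nor its locality is apparent from this definition.
We prove both, for every compact gauge algebra, every real representation of the quarks and all couplings and masses. The limit is a Poincar\'e covariant theory on Minkowski space which satisfies the Haag-Kastler and the Wightman axioms.
For massless quarks and a simple gauge algebra at level $k$, the massless states are exactly those of the coset theory, and all other states have $M^2\ge \gym^2(k+h^\vee)/2\pi$. In particular, massless adjoint QCD has a mass gap.
The limit and the gap are obtained by conformally transporting an energy bound of optimal degree, a method introduced by Carpi, Tanimoto and Weiner for primary fields.
For quarks of mass $m>0$ we further prove that the mass spectrum below $4m$ is discrete, and that it converges to the spectrum of the 't~Hooft equation as the number of colours grows.
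\end{abstract}

\section{Introduction}

One of the oldest goals of constructive quantum field theory is a non-abelian gauge theory which has local degrees of freedom, satisfies the Wightman or Haag-Kastler axioms and has a mass gap \cite{Seiler82}. Two spacetime dimensions are the natural place to begin. Pure Yang-Mills theory is well understood there \cite{Driver89}, but nothing propagates in it. The first real case is therefore Yang-Mills theory coupled to fermions, or QCD$_2$, with Lagrangian
\[
 -\tfrac14F^a_{\mu\nu}F^{a\,\mu\nu}+\overline\psi\,(i\gamma^\mu D_\mu-m)\psi,
 \qquad D_\mu=\partial_\mu-i\gym A^a_\mu T^a .
\]
Its abelian relatives were constructed long ago: the massless and massive Schwinger models in \cite{LS71,FS76} and the abelian Higgs model in \cite{BFS81}. For the group $\mathrm{SU}(2)$, a construction of the Euclidean measure was outlined in \cite{KK87}. We are not aware of a proof of the axioms, or of a mass gap, for QCD$_2$ with any non-abelian group.

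In physics the model has been studied mainly on a \emph{light front}, beginning with the solution by 't~Hooft for infinitely many colours \cite{tHooft74}. In light-cone gauge the gauge field can be eliminated. What remains is the colour-neutral part of a chiral conformal theory, with a Coulomb interaction between its currents $J^a$. In \emph{discretized light-cone quantization} (DLCQ) the light front is replaced by a circle \cite{PB85,HBP90,DK93}. For massless quarks the Hamiltonian is then
\begin{equation}\label{eq:introD}
 D=\mu^2\sum_a\sum_{j>0}\frac1{j^2}J^a_{-j}J^a_j ,
\end{equation}
where $\mu$ is proportional to $\gym$, and masses are computed by diagonalizing $L_0D$ at large eigenvalues of $L_0$. Kutasov and Schwimmer \cite{KS95} used this form of the Hamiltonian to argue that the massless sector is the coset theory. Delmastro, Gomis and Yu \cite{DGY23} derived, at the physical level of rigour, the criterion that the theory is gapped precisely when the coset is trivial.

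Three things must be proved to turn this into a quantum field theory. The limit of an infinite circle has to exist. A gap has to be uniform in the size of the circle. Finally, observables at spacelike distance have to commute. The last point is the least evident, since the Coulomb force acts instantaneously along the whole light front.

For the first two points we use an idea of Carpi, Tanimoto and Weiner \cite{CTW}. Let $\phi$ be a primary field of dimension $d$, let $T$ be the stress-energy tensor and let $g>0$ be a function on the circle. A suitable diffeomorphism carries the commuting pair $(L_0,\phi_0)$ to
\[
 \big(N\,T(g)+\mathrm{const},\ N^{d-1}\phi(g^{d-1})\big),\qquad N=\frac1{2\pi}\int\frac{d\theta}{g}.
\]
When $g$ acquires zeros, $N$ diverges. An estimate between $\phi_0$ and $L_0^{d-1}$ nevertheless survives, because the powers of $N$ cancel \cite[Proposition 3.2]{CTW}. In that work this gives local upper bounds on fields with $d>1$. Now \eqref{eq:introD} is the zero mode of the square of the electric field, which formally has dimension $d=0$. The optimal degree is thus $-1$, and the relevant estimate is a \emph{lower} bound $D\ge\kappa L_0^{-1}$. We let $g$ tend to the vector field of translations of the line. The transported pair converges to the two lightlike momenta $P,Q$ of the gauge theory, and the estimate becomes
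\[
 M^2=PQ\ge\kappa .
\]

Locality needs a different argument. It amounts to showing that $e^{-itQ}$, $t\ge0$, maps the algebra of a half-line into itself, that is, implements an endomorphism of the kind studied by Longo and Witten \cite{LW11}. The examples known to us come from second quantization \cite{LW11,BT13}. Our observation is that each single current $J^a$ is a free field, so that $Q$ is a sum of mutually non-commuting Hamiltonians of \emph{free massive bosons}. Each of them is defined on its own subspace and has the required property there. We show that the property is inherited by form sums. Modular theory converts the question to imaginary time, where the product formula of Kato \cite{Kato78} needs no assumption on domains. The conversion rests on the commutation relations of Borchers \cite{Borchers92}, used as in \cite{BDL07}. Related criteria for endomorphism semigroups and for Markov semigroups are found in \cite{Davidson96} and \cite{Cipriani97}.

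The outcome is Theorem \ref{th:main}, which gauges any Lie algebra of currents in any strongly local vertex operator algebra. For free fermions it gives QCD$_2$ as a Haag-Kastler net and as a Wightman theory, with no restriction on the coupling, and it proves the gap criterion above with an explicit constant. For massive quarks we also show that the two-quark continuum is absent and that isolated meson mass shells appear at weak coupling.

Let us state the limits of these results. We take the light-front Hamiltonian as the definition of the model, and we do not prove that it agrees with a limit of Euclidean lattice theories. We construct the bosonic observables in one vacuum. In the gapless cases, as always on a light front, the decoupled massless modes of the opposite chirality are not included. We do not compute the scattering matrix.

Section \ref{sec:prelim} collects the known facts that we use. In Section \ref{sec:bounds} we construct the continuum limit and prove the energy bound, and in Sections \ref{sec:sums} and \ref{sec:locality} we prove locality. Section \ref{sec:qcd} is devoted to QCD$_2$, its fields and its particles.

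\section{Preliminaries}\label{sec:prelim}

\subsection{Conformal nets on the light ray}

Let $V=\bigoplus_{K\ge0}V_K$ be a simple unitary vertex operator algebra (VOA) of central charge $c$, strongly local in the sense of \cite{CKLW18}. We write $\cH$ for its Hilbert space, $\Omega$ for the vacuum and $\A$ for its conformal net. We identify $S^1\setminus\{-1\}$ with $\RR$ by $x=\tan(\theta/2)$. The translations of $\RR$ are generated by
\[
 P=T(g),\qquad g(e^{i\theta})=1+\cos\theta .
\]
This operator is positive, with kernel $\CC\Omega$. The unitary $U(s)$ of the dilation $x\mapsto sx$ satisfies $U(s)PU(s)^*=sP$.

We use the following properties of M\"obius covariant nets, see \cite[Section 3]{CKLW18}. The vacuum is cyclic and separating for every $\A(I)$. The algebras $\A(\RR_\pm)$ are factors, they are each other's commutants, and they are generated by the algebras of bounded subintervals. The modular operator $\Delta$ of
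\[
 \M:=\A(\RR_+)
\]
with respect to $\Omega$ satisfies $\Delta^{it}=U(e^{-2\pi t})$. If $G$ is a compact group of unitary automorphisms of $V$, then $G$ preserves each $\A(I)$. The fixed point algebras, restricted to the space $\cH^G$ of invariant vectors, form a net $\A^G$ with the same properties.

As in \cite{CTW}, we approximate $g$ by the strictly positive functions $g+\eps$. Put
\[
 P_\eps=T(g+\eps)=P+\eps L_0,\qquad
 N_\eps=\frac1{2\pi}\int_{-\pi}^{\pi}\frac{d\theta}{g+\eps}=\frac1{\sqrt{\eps(2+\eps)}},\qquad
 U_\eps=U\Big(\sqrt{\tfrac{2+\eps}{\eps}}\Big).
\]
The dilation by $s$ carries $\partial_\theta=\frac12(1+x^2)\partial_x$ to $\frac12(s+x^2/s)\partial_x$. Hence
\begin{equation}\label{eq:transport}
 U_\eps L_0U_\eps^*=N_\eps P_\eps .
\end{equation}
This holds in every positive energy representation of the universal cover of the M\"obius group. The smooth vectors are a common core, so $P_\eps\to P$ in the strong resolvent sense.

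The irreducible representation of lowest weight $h>0$ can be realized on $L^2(\RR_+,dp)$. There $P$ is multiplication by $p$, and the finite energy vectors are
\begin{equation}\label{eq:laguerre}
 p^{h-1/2}e^{-p}\,w(p),\qquad w\text{ a polynomial}.
\end{equation}
On such one-particle spaces we write $l_0,p,p_\eps$ for $L_0,P,P_\eps$. The symbols $\Gamma$ and $\dG$ denote multiplicative and additive second quantization.

\subsection{Currents and free fermions}\label{sec:currents}

We fix a Lie algebra $\lie$ of hermitian currents in $V$, with a basis $\{J^a\}$ normalized by
\begin{equation}\label{eq:currents}
 [J^a_j,J^b_l]=i\sum_{b'}f^{abb'}J^{b'}_{j+l}+j\,\delta^{ab}\delta_{j+l,0}\1 .
\end{equation}
We choose the basis so that each $J^a$ lies in the centre or in a simple ideal. Let $G$ be the closure of the group generated by the automorphisms $e^{itJ^a_0}$. It is compact, and
\[
 \cH^G=\bigcap_a\cH_a,\qquad \cH_a:=\ker J^a_0 .
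\]

Put $\sigma_a=1$ if $J^a$ is central. Put $\sigma_a=k/(k+h^\vee)$ if it lies in a simple ideal of level $k$ and dual Coxeter number $h^\vee$. The Sugawara field $L^\lie$ has central charge $c_\lie=\sum_a\sigma_a$, and
\begin{equation}\label{eq:sugawara}
 L^\lie_0=\sum_a\sigma_a\Big(\tfrac12(J^a_0)^2+\sum_{j>0}J^a_{-j}J^a_j\Big),\qquad
 [L_0^\lie,J^a_j]=-jJ^a_j,\qquad 0\le L_0^\lie\le L_0,
\end{equation}
see \cite{GKO86,KR87}. The kernel of $L_0^\lie$ in $V$ is the \textbf{coset}
\[
 V_{\mathrm c}=\{\Psi\in V: J^a_j\Psi=0\text{ for all }a\text{ and all }j\ge0\}\subset V^G .
\]
It equals $\CC\Omega$ if and only if $c=c_\lie$. The projections $E_{\mathrm c}$ onto $\overline{V_{\mathrm c}}$ and $E_\Omega$ onto $\CC\Omega$ commute with the M\"obius group.

For a fixed $a$, the relations \eqref{eq:currents} are those of the Heisenberg algebra. Therefore
\begin{equation}\label{eq:factor}
 \cH_a=\F\otimes\cL_a ,
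\end{equation}
where $\F$ is the bosonic Fock space over the representation with $h=1$, and $J^a$ acts on the first factor only. The M\"obius group acts by a tensor product representation, and $V\cap\cH_a$ is the algebraic tensor product of the spaces of finite energy vectors. Let $\U$ be the $\mathrm U(1)$-current net on $\F$.

For $t\ge0$, the function $\varphi(p)=e^{-it/p}$ is inner in the upper half-plane and satisfies $\varphi(-p)=\overline{\varphi(p)}$ on the real line. By \cite{LW11}, it follows that
\begin{equation}\label{eq:LW}
 \Gamma(e^{-it/p})\,\U(\RR_+)\,\Gamma(e^{-it/p})^*\subset\U(\RR_+),\qquad t\ge0 .
\end{equation}
This expresses the locality of the free massive scalar field, whose restriction to a light ray is $\U$ \cite{GLW98}.

Our main example will be called the \textbf{fermionic case}. Take $n$ real chiral fermions
\[
 \chi_i(x)=\frac1{\sqrt{2\pi}}\int_0^\infty\big(b_i(p)e^{-ipx}+b_i(p)^*e^{ipx}\big)dp
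\]
on the antisymmetric Fock space over $L^2(\RR_+)\otimes\CC^n$, with $h=\frac12$. Let $V$ consist of the even finite energy vectors. It is strongly local, and $\A(I)$ is the even part of the algebra generated by the fermions in $I$ \cite{CGH}. A subalgebra $\lie\subset\mathfrak{so}(n)$ gives the currents
\[
 J^a(x)=\tfrac12\sum_{i,i'}t^a_{ii'}:\!\chi_i(x)\chi_{i'}(x)\!:\,,\qquad \mathrm{tr}(t^at^b)=2\delta^{ab},
\]
where the matrices $t^a$ are hermitian and purely imaginary.

\subsection{Quadratic forms}

By a \textbf{form} we mean a closed positive quadratic form $q$, not necessarily densely defined, with $q[\Psi]=\infty$ outside its domain. A finite sum of forms is a form. Let $E_q$ be the projection onto the closure of the domain. Then $q$ comes from a positive self-adjoint operator $X$ on $E_q\cH$. We also write $X[\Psi]$ for $q[\Psi]$, and we set
\[
 e^{-zq}:=e^{-zX}E_q,\qquad \mathrm{Re}\,z\ge0 .
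\]
Inequalities between positive operators are meant in the sense of forms. We need two classical theorems.
\begin{enumerate}[(a)]
\item If densely defined forms increase pointwise to a densely defined form, then the associated operators converge in the strong resolvent sense \cite{Simon78}.
\item For any two forms $q_1,q_2$ and any $t>0$, the products $(e^{-tq_1/r}e^{-tq_2/r})^r$ converge strongly to $e^{-t(q_1+q_2)}$ as $r\to\infty$ \cite{Kato78,KM78}.
\end{enumerate}

\section{Light-front Hamiltonians and locality}

Let $V$ and $\lie$ be as above. We fix couplings $\mu_a>0$ which are constant on each simple ideal. In the fermionic case we also fix a real symmetric mass matrix $\mathsf m\ge0$ commuting with all $t^a$, and we call its smallest eigenvalue $m$. In all other cases $m=0$, and terms containing $\mathsf m$ are to be omitted.

\subsection{From global to light-front energy bounds}\label{sec:bounds}

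The \textbf{DLCQ Hamiltonian} is the operator
\begin{equation}\label{eq:D}
 D=D_\lie+\dG(l_0^{-1}\otimes\mathsf m^2),\qquad
 D_\lie=\sum_a\mu_a^2\sum_{j>0}\frac1{j^2}J^a_{-j}J^a_j .
\end{equation}
It commutes with $G$ and $L_0$, so it preserves the finite-dimensional spaces $V_K^G$. We regard it as a positive self-adjoint operator on $\cH^G$. Together with \eqref{eq:transport}, we consider
\[
 Q_\eps:=N_\eps\,U_\eps DU_\eps^* .
\]
This plays the role of $\phi((g+\eps)^{d-1})$ for $d=0$. It commutes with $P_\eps$, and $P_\eps Q_\eps$ is unitarily equivalent to $L_0D$ for every $\eps$.

To describe the limit, let $q_a$ be the form on $\cH$ which equals $\dG(p^{-1})\otimes\1$ on $\cH_a=\F\otimes\cL_a$ and is infinite outside $\cH_a$. Let $q_{\mathsf m}$ be the form of the fermionic operator $\dG(p^{-1}\otimes\mathsf m^2)$. Put
\begin{equation}\label{eq:q}
 q=\sum_a\mu_a^2\,q_a+q_{\mathsf m}.
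\end{equation}

\begin{proposition}\label{pr:limit}
The domain of $q$ is a dense subspace of $\cH^G$. The associated operator $Q\ge0$ on $\cH^G$ commutes strongly with $P$, and
\[
 Q\Omega=0,\qquad U(s)QU(s)^*=s^{-1}Q .
\]
As $\eps\downarrow0$, the operators $Q_\eps$ increase to $Q$ as forms, and converge to it in the strong resolvent sense.
\end{proposition}

\begin{proof}
The domain is contained in $\bigcap_a\cH_a=\cH^G$. For $h=1$, all vectors \eqref{eq:laguerre} lie in the form domain of $p^{-1}$. Thus $q_a$ is finite on $V\cap\cH_a$, and in particular on $V^G$. This proves density when there is no mass term.

For $h=\frac12$, the vectors \eqref{eq:laguerre} with $w(0)=0$ lie in the form domain of $p^{-1}$. They are dense: if $f$ is orthogonal to them, then the Laplace transform of $pf(p)$ vanishes to infinite order at $1$. Tensor them with $\CC^n$ and take the even part of the algebraic Fock space. This is a dense $G$-invariant subspace of $V$ on which $q_{\mathsf m}$ is finite. It is preserved by averaging over $G$, because every orbit in it spans a finite-dimensional space. Its invariant vectors are therefore dense in $\cH^G$, and $q$ is finite on them.

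Each summand of \eqref{eq:q} vanishes at $\Omega$, is invariant under $\Psi\mapsto e^{ixP}\Psi$, and is multiplied by $s$ under $\Psi\mapsto U(s)\Psi$. This gives the stated properties of $Q$.

On $\cH_a$ we have $\sum_{j>0}j^{-2}J^a_{-j}J^a_j=\dG(l_0^{-1})\otimes\1$. All terms in \eqref{eq:D} commute with $L_0$, so the form of $D$ is the sum of their forms on the whole of $\cH^G$. By \eqref{eq:transport} in the one-particle spaces,
\[
 Q_\eps[\Psi]=\sum_a\mu_a^2\,\big(\dG(p_\eps^{-1})\otimes\1_{\cL_a}\big)[\Psi]+\dG(p_\eps^{-1}\otimes\mathsf m^2)[\Psi],\qquad\Psi\in\cH^G .
\]
For $0<\eps'<\eps$ we have $p\le p_{\eps'}\le p_\eps$. Hence, for every $\delta>0$,
\[
 (p_\eps+\delta)^{-1}\le p_\eps^{-1}\le p_{\eps'}^{-1}\le p^{-1}.
\]
The leftmost operator tends strongly to $(p+\delta)^{-1}$ as $\eps\downarrow0$. Letting $\delta\downarrow0$ afterwards, we see that $p_\eps^{-1}$ increases to $p^{-1}$ as a form. The same argument applies after tensoring with an identity operator. Summing over the particles and over the particle number, we obtain $Q_\eps[\Psi]\uparrow q[\Psi]$ for every $\Psi\in\cH^G$. Now (a) applies.
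\end{proof}

Next we prove the global bound of degree $-1$. Set
\begin{equation}\label{eq:kappa}
 \kappa=\min_a\frac{\mu_a^2}{\sigma_a},\qquad Z=\kappa\,(\1-E_{\mathrm c})+4m^2(\1-E_\Omega).
\end{equation}
The operator $Z$ commutes with the M\"obius group and annihilates $\Omega$. Below, the inverses of $L_0$, $P_\eps$ and $P$ are taken on the orthogonal complement of $\Omega$.

\begin{lemma}\label{lm:global}
On $\cH^G$ it holds that $D\ge ZL_0^{-1}$.
\end{lemma}

\begin{proof}
The operators $D_\lie$, $L_0$ and $L_0^\lie$ commute. Let $\Psi\in V^G_K$ satisfy $L_0^\lie\Psi=\lambda\Psi$ with $\lambda>0$. By \eqref{eq:sugawara}, $\lambda\le K$, and $J^a_j\Psi=0$ for $j>\lambda$. Since also $J^a_0\Psi=0$,
\[
 D_\lie[\Psi]\ge\frac{\kappa}{\lambda^2}\sum_a\sigma_a\sum_{j>0}\|J^a_j\Psi\|^2
 =\frac\kappa\lambda\|\Psi\|^2\ge\frac\kappa K\|\Psi\|^2 .
\]
Thus $D_\lie\ge\kappa(\1-E_{\mathrm c})L_0^{-1}$. In the fermionic case, a state orthogonal to $\Omega$ contains $r\ge2$ particles. If their $l_0$-eigenvalues $\lambda_i$ add up to $K$, then $\sum_i\lambda_i^{-1}\ge r^2/K\ge4/K$. This gives the second term of $Z$.
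\end{proof}

\begin{proposition}\label{pr:gap}
The operator $M^2:=PQ$ on $\cH^G$ satisfies $M^2\ge Z$. If there is no mass term, then $\ker M=\overline{V_{\mathrm c}}$.
\end{proposition}

\begin{proof}
We conjugate Lemma \ref{lm:global} by $U_\eps$ and multiply by $N_\eps$. By \eqref{eq:transport}, the divergent factor cancels:
\[
 Q\ge Q_\eps\ge N_\eps Z(N_\eps P_\eps)^{-1}=ZP_\eps^{-1}\ge Z(P_\eps+\delta)^{-1}.
\]
Letting $\eps\downarrow0$ and then $\delta\downarrow0$, we get $Q\ge ZP^{-1}$. If the $P$-spectrum of $\Psi$ is a compact subset of $(0,\infty)$, it follows that $M^2[\Psi]=Q[P^{1/2}\Psi]\ge Z[\Psi]$. Both $M^2$ and $Z$ commute with the spectral projections of $P$ and annihilate $\Omega$, so the inequality holds for all $\Psi$.

Without a mass term, $D$ vanishes on $\overline{V_{\mathrm c}}$. This space is invariant under dilations, so every $Q_\eps$ vanishes on it, and hence so does $Q$. The opposite inclusion follows from $M^2\ge Z$.
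\end{proof}

\subsection{Sums of causal forms}\label{sec:sums}

A form $q'$ on $\cH$ will be called \textbf{homogeneous} if $q'[\Omega]=0$ and $q'[U(s)\Psi]=s\,q'[\Psi]$ for all $s>0$ and all $\Psi$. We call it \textbf{causal} if, in addition, for every $t>0$ there is a unital completely positive map $\Phi_t:\M\to\M$ such that
\begin{equation}\label{eq:causal}
 \Phi_t(A)\Omega=e^{-itq'}A\Omega,\qquad A\in\M .
\end{equation}
We allow completely positive maps because $e^{-itq'}$ contains the projection $E_{q'}$. A positive multiple of a causal form is causal.

\begin{lemma}\label{lm:wick}
Let $q'$ be homogeneous, $t>0$ and $\Psi\in\dom(\Delta^{1/4})$. Then $e^{-itq'}\Psi\in\dom(\Delta^{1/4})$ and
\[
 \Delta^{1/4}e^{-itq'}\Psi=e^{-tq'}\Delta^{1/4}\Psi .
\]
\end{lemma}

\begin{proof}
Let $X$ be the operator of $q'$. By homogeneity, $E_{q'}$ commutes with $\Delta^{iz}$ and $\Delta^{iz}X\Delta^{-iz}=e^{2\pi z}X$ for real $z$. Let $\Xi$ have compact spectrum with respect to $\log\Delta$. For real $z$,
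\[
 \<\Delta^{-i\bar z}\Xi,\,e^{-itq'}\Psi\>=\<\Xi,\,\exp(-ite^{2\pi z}q')\,\Delta^{iz}\Psi\>.
\]
On the strip $-\frac14\le\mathrm{Im}\,z\le0$ we have $\mathrm{Re}(ite^{2\pi z})\ge0$. Both sides are therefore continuous on the strip and holomorphic in its interior, and they agree throughout. At $z=-i/4$ we obtain
\[
 \<\Delta^{1/4}\Xi,e^{-itq'}\Psi\>=\<\Xi,e^{-tq'}\Delta^{1/4}\Psi\>.
\]
The vectors $\Xi$ form a core for $\Delta^{1/4}$, and the claim follows.
\end{proof}

Recall that $\M\Omega\subset\dom(\Delta^{1/4})$ and that $\Delta^{1/4}$ is injective. For a homogeneous form, \eqref{eq:causal} is thus equivalent to
\begin{equation}\label{eq:euclid}
 \Delta^{1/4}\Phi_t(A)\Omega=e^{-tq'}\Delta^{1/4}A\Omega,\qquad A\in\M .
\end{equation}

\begin{proposition}\label{pr:sum}
The sum of two causal forms is causal.
\end{proposition}

\begin{proof}
Let $q',q''$ be causal, with maps $\Phi'_t,\Phi''_t$. Their sum is homogeneous. Fix $t>0$ and put $\Theta_r=(\Phi'_{t/r}\circ\Phi''_{t/r})^r$. By \eqref{eq:euclid} and the product formula (b),
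\[
 \Delta^{1/4}\Theta_r(A)\Omega=\big(e^{-tq'/r}e^{-tq''/r}\big)^r\Delta^{1/4}A\Omega
 \longrightarrow e^{-t(q'+q'')}\Delta^{1/4}A\Omega .
\]
The unital completely positive maps of $\M$ into itself form a compact set for pointwise $\sigma$-weak convergence. Let $\Phi_t$ be a cluster point of $(\Theta_r)$. For $\Xi\in\dom(\Delta^{1/4})$ we get
\[
 \<\Delta^{1/4}\Xi,\Phi_t(A)\Omega\>=\<\Xi,e^{-t(q'+q'')}\Delta^{1/4}A\Omega\>,
\]
which is \eqref{eq:euclid} for $q'+q''$.
\end{proof}

\subsection{Locality through abelian subalgebras}\label{sec:locality}

\begin{lemma}\label{lm:abelian}
The forms $q_a$ and $q_{\mathsf m}$ are causal.
\end{lemma}

\begin{proof}
Homogeneity was noted in the proof of Proposition \ref{pr:limit}. Fix $a$, and let $\N\subset\M$ be the fixed point algebra of the group $e^{itJ_0^a}$. Averaging over the closure of this group gives a conditional expectation $\mathcal E:\M\to\N$, and $\mathcal E(A)\Omega$ is the projection of $A\Omega$ onto $\cH_a$.

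The algebra $\N$ leaves $\cH_a$ invariant, and it acts faithfully there because $\Omega$ is separating. It contains $e^{iJ^a(f)}$ for real $f$ supported in $\RR_+$, and it commutes with these operators for $f$ supported in $\RR_-$. By \eqref{eq:factor} and $\U(\RR_-)'=\U(\RR_+)$,
\[
 \U(\RR_+)\otimes\1\ \subset\ \N|_{\cH_a}\ \subset\ \U(\RR_+)\,\overline\otimes\,B(\cL_a).
\]
Since $\U(\RR_+)$ is a factor, the splitting theorem of Ge and Kadison \cite{GK96} says that every von Neumann algebra between these two has the form $\U(\RR_+)\,\overline\otimes\,\mathcal C$. By \eqref{eq:LW}, conjugation by $\Gamma(e^{-it/p})\otimes\1$ therefore defines a unital endomorphism $\rho_t$ of $\N$ for $t>0$. The map $\Phi_t=\rho_t\circ\mathcal E$ satisfies \eqref{eq:causal} for $q_a$.

For the mass term, let $f\in L^2(\RR_+,\RR^n)$ and $\hat f(p)=\int e^{ipx}f(x)dx$. The matrix function $e^{-it\mathsf m^2/p}$ is holomorphic and bounded in the upper half-plane, and its values at $p$ and $-p$ are complex conjugate for real $p$. By the Paley-Wiener theorem, $e^{-it\mathsf m^2/p}\hat f=\hat f_t$ for some $f_t\in L^2(\RR_+,\RR^n)$. Conjugation by $\Gamma(e^{-it\mathsf m^2/p})$ sends $\chi(f)$ to $\chi(f_t)$ and preserves parity. It thus restricts to an endomorphism of $\M$ satisfying \eqref{eq:causal}, cf.\ \cite{LW11,BT13}.
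\end{proof}

From now on we work on $\cH^G$, and we put $\R=\A^G(\RR_+)$.

\begin{proposition}\label{pr:endo}
For $t\ge0$ it holds that $e^{-itQ}\R\,e^{itQ}\subset\R$.
\end{proposition}

\begin{proof}
By Lemma \ref{lm:abelian} and Proposition \ref{pr:sum}, the form $q$ is causal. Let $t>0$, let $\Phi_t$ be the corresponding map and let $A\in\M^G$. By Proposition \ref{pr:limit}, $E_q$ is the projection onto $\cH^G$, so
\[
 \Phi_t(A)\Omega=e^{-itQ}A\Omega .
\]
This vector is $G$-invariant and $\Omega$ is separating, hence $\Phi_t(A)\in\M^G$.

By the Schwarz inequality, the operator $\Phi_t(A^*A)-\Phi_t(A)^*\Phi_t(A)$ is positive. Its vacuum expectation value is
\[
 \<\Omega,e^{-itQ}A^*A\Omega\>-\|e^{-itQ}A\Omega\|^2=0,
\]
so it vanishes. Equality in the Schwarz inequality implies $\Phi_t(BA)=\Phi_t(B)\Phi_t(A)$ for all $B$ \cite{Choi74}. For $A,B\in\M^G$ we conclude that
\[
 e^{-itQ}B\,A\Omega=\Phi_t(B)\,e^{-itQ}A\Omega .
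\]
The vectors $A\Omega$ are dense in $\cH^G$. Therefore $e^{-itQ}Be^{itQ}=\Phi_t(B)$ on $\cH^G$.
\end{proof}

\paragraph{The net on Minkowski space.}
We use the lightlike coordinates $x=\frac12(x^0-x^1)$ and $y=\frac12(x^0+x^1)$. Let the translations act by
\[
 U(x,y)=e^{ixP+iyQ},
\]
and let the boost $(x,y)\mapsto(sx,y/s)$ act by $U(s)$. By Proposition \ref{pr:limit}, this is a strongly continuous unitary representation of the proper orthochronous Poincar\'e group. Its energy is $\frac12(P+Q)$ and its squared mass is $M^2=PQ$.

Write $\R_{x,y}=U(x,y)\R\,U(x,y)^*$. Following \cite{Borchers92}, we assign to the double cone $O=(x_1,x_2)\times(y_1,y_2)$ the algebra
\[
 \B(O)=\R_{x_1,y_2}\cap(\R_{x_2,y_1})' .
\]

\begin{theorem}\label{th:main}
For all couplings $\mu_a>0$ and all masses, $(\B,U,\Omega)$ is a Haag-Kastler net on two-dimensional Minkowski space. More precisely:
\begin{enumerate}[(1)]
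\item $\B$ is isotonous, local, Poincar\'e covariant and irreducible. The spectrum condition holds, and the translation invariant vectors are the multiples of $\Omega$.
\item $\B(O)$ contains $e^{iyQ}\A^G((x_1,x_2))e^{-iyQ}$ for every $y\in[y_1,y_2]$. The vacuum is cyclic for every $\B(O)$.
\item $\B$ satisfies Haag duality and the Bisognano-Wichmann property.
\item $M^2\ge\kappa(\1-E_{\mathrm c})+4m^2(\1-E_\Omega)$. Without a mass term, $\ker M=\overline{V_{\mathrm c}}$, and the theory has a mass gap if and only if $c=c_\lie$.
\end{enumerate}
\end{theorem}

\begin{proof}
By the covariance of $\A^G$ and Proposition \ref{pr:endo},
\begin{equation}\label{eq:wedges}
 \R_{x,y}\subset\R_{x',y'}\qquad\text{if } x\ge x',\ y\le y' .
\end{equation}
Isotony follows. If $O$ and $\tilde O$ are spacelike separated, then, after exchanging them if necessary, $x_1\ge\tilde x_2$ and $y_2\le\tilde y_1$. In this case
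\[
 \B(O)\subset\R_{x_1,y_2}\subset\R_{\tilde x_2,\tilde y_1}\subset\B(\tilde O)' .
\]
Covariance holds because $U(s)$ preserves $\R$. The spectrum condition is the positivity of $P$ and $Q$, and the vacuum is unique because $\ker P=\CC\Omega$.

The algebra $e^{iyQ}\A^G((x_1,x_2))e^{-iyQ}$ lies in $\R_{x_1,y}\cap(\R_{x_2,y})'$. By \eqref{eq:wedges}, it lies in $\B(O)$ when $y_1\le y\le y_2$. The vacuum is cyclic for $\A^G((x_1,x_2))$ and is fixed by $e^{iyQ}$. This proves (2).

Apply (2) with $y=0$ to the double cones in the wedge $W=\{x>0,\,y<0\}$, and to those in $-W$. It shows that they generate $\R$ and $\A^G(\RR_-)=\R'$, respectively. As $\R$ is a factor, the net is irreducible. The two components of the causal complement of $O$ generate $(\R_{x_1,y_2})'$ and $\R_{x_2,y_1}$, which gives Haag duality. The modular group of $\R$ is the group of boosts $U(e^{-2\pi t})$. This proves (3).

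Part (4) is Proposition \ref{pr:gap}, together with the fact that $V_{\mathrm c}=\CC\Omega$ exactly when $c=c_\lie$.
\end{proof}

\section{Two-dimensional QCD as a Haag-Kastler net}\label{sec:qcd}

In this section we are in the fermionic case.

\subsection{The Hamiltonian and its mass gap}

We first check that $Q$ is the Hamiltonian used in the physics literature. For $p>0$, the Fourier transform $\tilde J^a(p)=\int e^{ipx}J^a(x)dx$ is the sum of
\[
 S^a(p)=\sum_{i,i'}t^a_{ii'}\int_0^\infty b_i(u)^*b_{i'}(u+p)\,du,\qquad
 R^a(p)=\frac12\sum_{i,i'}t^a_{ii'}\int_0^p b_i(u)b_{i'}(p-u)\,du .
\]
Let $\Psi_r$ be the $r$-particle component of a vector $\Psi$. For almost every $p$, we understand $\tilde J^a(p)\Psi$ as the sequence of components $S^a(p)\Psi_r+R^a(p)\Psi_{r+2}$. Its norm may be infinite.

\begin{lemma}\label{lm:formula}
For every $\Psi\in\cH^G$,
\begin{equation}\label{eq:canonical}
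 Q[\Psi]=\sum_a\mu_a^2\int_0^\infty\|\tilde J^a(p)\Psi\|^2\,\frac{dp}{p^2}+\dG(p^{-1}\otimes\mathsf m^2)[\Psi].
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha(p)$ be the annihilation operator on $\F$ in \eqref{eq:factor}, so that $q_a[\Psi]=\int p^{-1}\|\alpha(p)\Psi\|^2dp$. Take $f\in C_c^\infty(\RR_+)$ and smear $J^a$ with $x\mapsto\int f(p)e^{ipx}dp$. The result is $\int f(p)\tilde J^a(p)dp$, and on $\cH_a$ it is also $\int f(p)\sqrt p\,\alpha(p)dp$.

A vector of $V\cap\cH_a$ has finitely many components with respect to both the fermion number and the boson number. We move the smeared current onto such a vector. As $V$ has countable dimension, we find that, for almost every $p$, the sequences $\tilde J^a(p)\Psi$ and $\sqrt p\,\alpha(p)\Psi$ define the same functional on $V\cap\cH_a$. All their components lie in $\cH_a$, so the norm of this functional is the norm of either sequence.
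\end{proof}

The first term of \eqref{eq:canonical} is the normal ordered energy of the electric field, which is proportional to $\partial_x^{-1}J^a$ by the Gauss law. Let $\lie$ be simple of level $k$, and use the normalization in which $\mathrm{tr}(T^aT^b)=\frac12\delta^{ab}$ in the defining representation of $\mathrm{SU}(N_c)$. Then \eqref{eq:canonical} is the light-front Hamiltonian of QCD$_2$ \cite{HBP90,KS95}, with
\[
 \mu_a^2=\frac{\gym^2k}{2\pi},\qquad\text{so that}\qquad\kappa=\frac{\gym^2(k+h^\vee)}{2\pi}.
\]
Theorem \ref{th:main} now gives the following.

\begin{corollary}\label{cr:qcd}
Light-front QCD$_2$ defines a Haag-Kastler net for every gauge algebra $\lie\subset\mathfrak{so}(n)$ and all couplings and masses. If all quarks are massive, it has a mass gap of at least $2m$. If they are massless, it has a mass gap if and only if $c_\lie=n/2$, and the gap is then at least $\sqrt\kappa$.
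\end{corollary}

For one Majorana quark in the adjoint representation of a simple $\lie$, we have $k=h^\vee$ and $c_\lie=\frac12\dim\lie=n/2$. Thus, for every $m\ge0$,
\[
 M^2\ge\frac{\gym^2h^\vee}{\pi}+4m^2\qquad\text{on the complement of the vacuum.}
\]
The list of all representations with $c_\lie=n/2$ is that of the isotropy representations of symmetric spaces \cite{GNO85}. For $\lie=\mathfrak{so}(2)$ and $m=0$ one has $\cH^G=\F$, and we recover the free boson of the Schwinger model. Its mass is $\sqrt\kappa$, so the constant in Theorem \ref{th:main} cannot be improved in general.

\subsection{Wightman fields}

Let $\phi(x)$ be the field on $\RR$ associated with a quasi-primary vector of weight $d$ in $V^G$. It is a colour-neutral Wick polynomial in $\chi$ and its derivatives. For $F\in\mathcal S(\RR^2)$ we set
\begin{equation}\label{eq:field}
 \phi(F)=\int e^{iyQ}\,\phi\big(F(\cdot,y)\big)\,e^{-iyQ}\,dy .
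\end{equation}

\begin{proposition}\label{pr:wightman}
The fields \eqref{eq:field} satisfy the Wightman axioms on the domain $\mathcal D=C^\infty(P)\cap\cH^G$. They transform under boosts as $U(s)\phi(x,y)U(s)^*=s^d\phi(sx,y/s)$.
\end{proposition}

\begin{proof}
The annihilation part of $\partial^r\chi_i(x)$ preserves the spectral subspace $P\le\Lambda$. There it involves only momenta below $\Lambda$, so its norm is at most $\Lambda^{r+1/2}$. Let $\Pi_j$ be the spectral projection of $P$ for $[j,j+1)$. By normal ordering,
\[
 \|\Pi_j\phi(x)\Pi_l\|\le C(1+j+l)^d .
\]
As a function of $x$, this operator has Fourier spectrum within distance $1$ of $j-l$. Hence for each $r$ there is a Schwartz seminorm $\|\cdot\|_r$ with
\[
 \|\Pi_j\phi(f)\Pi_l\|\le(1+j+l)^d(1+|j-l|)^{-r}\|f\|_r .
\]
It follows that $(f,\Psi)\mapsto\phi(f)\Psi$ is continuous from $\mathcal S(\RR)\times\mathcal D$ to the Fr\'echet space $\mathcal D$. This agrees with the closed smeared field of the conformal net, because $C^\infty(L_0)$ is a core for every power of $P$.

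The group $e^{iyQ}$ acts continuously on $\mathcal D$ and preserves the seminorms $\|P^r\Psi\|$. So \eqref{eq:field} is an operator-valued tempered distribution with invariant domain $\mathcal D$. The family is closed under hermitian conjugation, and covariance follows from Proposition \ref{pr:limit}.

If $F$ is supported in a double cone $O$, the integrand of \eqref{eq:field} is affiliated with $\B(O)$ by Theorem \ref{th:main}(2). Closed operators affiliated with commuting von Neumann algebras commute on a common invariant domain \cite[Proposition 2.1]{CKLW18}. Integration and a partition of unity give locality.

Finally, the vectors $\phi(f)\Omega$ are limits of vectors $\phi(F)\Omega$. They span a dense subspace of $\cH^G$, since $V^G$ is spanned by its quasi-primary vectors and their $L_{-1}$-descendants.
\end{proof}

\subsection{An energy bound for the two-quark component}

We now assume that $\lie$ is semisimple, that it annihilates no nonzero vector of $\RR^n$, and that $\mathsf m=m\1$ with $m>0$. Then the matrix
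\[
 \mathsf C=\sum_a\mu_a^2(t^a)^2
\]
is strictly positive. We put $\mu=\max_a\mu_a$.

We separate the total momentum by writing
\[
 \Psi_r(p_1,\dots,p_r)=f(p)\,p^{-(r-1)/2}\varphi_r(\xi_1,\dots,\xi_r),\qquad p=\sum_ip_i,\quad\xi_i=p_i/p .
\]
This identifies $\cH^G\ominus\CC\Omega$ with $L^2(\RR_+)\otimes\K$, where $\K=\K_2\oplus\K_4\oplus\cdots$. Translations and dilations of the light ray act irreducibly on the first factor and trivially on the second. As $M^2$ commutes with both, $M^2=\1\otimes\mathsf M^2$ and
\[
 Q[f\otimes\varphi]=p^{-1}[f]\;\mathsf M^2[\varphi].
\]
An eigenvector of $\mathsf M$ is a particle species.

An element of $\K_2$ is a function of $\xi=\xi_1\in(0,1)$ with values in $(\CC^n\otimes\CC^n)^G$, antisymmetric under the exchange of the two particles. On $\K_2$ we define the \textbf{'t~Hooft form}
\[
 \tau[\varphi]=m^2\int_0^1\frac{|\varphi(\xi)|^2}{\xi(1-\xi)}\,d\xi
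 +\frac12\int_0^1\!\!\int_0^1\frac{|(\mathsf C^{1/2}\otimes\1)(\varphi(\xi)-\varphi(\eta))|^2}{(\xi-\eta)^2}\,d\xi\,d\eta .
\]
It is closed and densely defined, and it controls the $H^{1/2}(0,1)$-norm. So its operator has compact resolvent, with eigenvalues $\tau_1\le\tau_2\le\cdots\to\infty$. Let $M_1^2\le M_2^2\le\cdots$ be the min-max values of $\mathsf M^2$.

\begin{proposition}\label{pr:mesons}
For all couplings, the essential spectrum of $\mathsf M$ is contained in $[4m,\infty)$, and $M_j^2\le\tau_j$. If $\mu<m$, then moreover
\begin{equation}\label{eq:twosided}
 M_j^2\ge\Big(1-\frac\mu m\Big)\min\{\tau_j,16m^2\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\Psi=f\otimes\varphi$ with $p^{-1}[f]=1$. The mass term is diagonal in the particle number, and $\sum_i\xi_i^{-1}\ge r^2$ gives
\begin{equation}\label{eq:threshold}
 \dG(p^{-1})[\Psi_r]\ge r^2\|\varphi_r\|^2 .
\end{equation}
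For $r=2$ the mass term is the first term of $\tau[\varphi_2]$.

On invariant tensors, $\1\otimes t^a$ acts as $-t^a\otimes\1$. Therefore
\[
 (S^a(p)\Psi_2)(p_1,p_2)=(t^a\otimes\1)\big(\Psi_2(p_1+p,p_2)-\Psi_2(p_1,p_2+p)\big).
\]
Take $p'=p_1+p_2+p$, $\xi=(p_1+p)/p'$ and $\eta=p_1/p'$ as new variables, so that $0<\eta<\xi<1$. We find that $\sum_a\mu_a^2\int p^{-2}\|S^a(p)\Psi_2\|^2dp$ is the second term of $\tau[\varphi_2]$.

Furthermore $R^a(p)\Psi_2=0$. Indeed, as $a$ varies these multiples of $\Omega$ define an invariant vector of the adjoint representation, and $\lie$ is semisimple. By Lemma \ref{lm:formula}, the form of $\mathsf M^2$ therefore restricts to $\tau$ on $\K_2$. The min-max principle gives $M_j^2\le\tau_j$.

For the lower bound we estimate the annihilation of a pair. The matrices $t^a/\sqrt2$ are orthonormal, so the Bessel and Cauchy-Schwarz inequalities give
\[
 \sum_a\|R^a(p)\Psi_4\|^2\le\frac p2\int_0^p\sum_{i,i'}\|b_i(u)b_{i'}(p-u)\Psi_4\|^2du .
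\]
We use $(u+u')^{-1}\le\frac14(u^{-1}+u'^{-1})$ and the fact that $\Psi_4$ has four particles. This yields
\[
 \sum_a\int_0^\infty\|R^a(p)\Psi_4\|^2\frac{dp}{p^2}
 \le\frac12\iint\sum_{i,i'}\frac{\|b_i(u)b_{i'}(u')\Psi_4\|^2}{u+u'}\,du\,du'
 \le\frac34\,\dG(p^{-1})[\Psi_4].
\]

Suppose that $Q[\Psi]<\infty$. In the first term of \eqref{eq:canonical} we keep only the two-particle component $S^a(p)\Psi_2+R^a(p)\Psi_4$. For $0<\vartheta<1$ and any two vectors,
\[
 \|v+v'\|^2\ge(1-\vartheta)\|v\|^2-(\vartheta^{-1}-1)\|v'\|^2 .
\]
Together with \eqref{eq:threshold}, this gives
\[
 \mathsf M^2[\varphi]\ge(1-\vartheta)\,\tau[\varphi_2]+16\,m_\vartheta^2\,\|\varphi-\varphi_2\|^2,\qquad
 m_\vartheta^2:=m^2-\tfrac34\mu^2(\vartheta^{-1}-1),
\]
whenever $m_\vartheta^2>0$. By the min-max principle,
\[
 M_j^2\ge\min\{(1-\vartheta)\tau_j,\,16m_\vartheta^2\}.
\]
The bottom of the essential spectrum of $\mathsf M^2$ is $\lim_jM_j^2$. Letting $j\to\infty$ and then $\vartheta\uparrow1$, we see that it is at least $16m^2$. If $\mu<m$, the choice $\vartheta=\mu/m$ gives $m_\vartheta^2\ge(1-\vartheta)m^2$, and hence \eqref{eq:twosided}.
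\end{proof}

\subsection{Some properties of the QCD nets}

We keep the assumptions of the previous subsection, except in the last paragraph, which holds in general.

\paragraph{Mesons.}
Without the gauge interaction, the neutral two-quark states give a continuous mass spectrum starting at $2m$. By Proposition \ref{pr:mesons}, any nonzero coupling removes this continuum from $[2m,4m)$. In this sense the quarks are confined. Each $j$ with $\tau_j<16m^2$ gives an isolated mass shell of finite multiplicity. Smooth test functions supported near $\xi=\frac12$ show that $\tau_j\to4m^2$ for every $j$ as the couplings tend to zero. The number of meson species is therefore arbitrarily large at weak coupling.

\paragraph{The limit of many colours.}
Take $\mathrm{SU}(N_c)$, $N_c\ge3$, with one Dirac quark in the defining representation. Then $\K_2\cong L^2(0,1)$, and
\[
 \mathsf C=\frac{\gym^2}{\pi}\,\frac{N_c^2-1}{2N_c},\qquad\mu^2=\frac{N_c}{N_c^2-1}\,\mathsf C .
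\]
The eigenvalue equation of $\tau$ is the equation of \cite{tHooft74}. Keep $m$ and $\mathsf C$ fixed, so that $\tau$ does not depend on $N_c$. For each $j$ with $\tau_j<16m^2$, Proposition \ref{pr:mesons} gives
\[
 M_j^2=\tau_j+O(N_c^{-1/2}),\qquad N_c\to\infty .
\]

\paragraph{Comparison with free fields.}
Consider a finite tensor product of copies of $\U$ with an even fermion net. Equip it with the second quantized Hamiltonian for some positive masses, and pass to the fixed points of a compact group of orthogonal transformations commuting with the masses. This describes the invariant observables of free massive scalar and Majorana fields. Its particle species are the invariant scalar fields, and each of them contributes a vector of weight one on the light ray.

Both this net on the light ray and $\A^G$ are strongly additive, as fixed point nets of strongly additive conformal nets under compact groups \cite{Xu05}. Their interval algebras are thus relative commutants of translated wedge algebras. Their M\"obius representations are generated by the modular groups of these algebras. So an isomorphism of the two Minkowski nets which preserves the vacuum would force $\mathsf M$ to have at most $\dim V_1^G$ eigenvalues, counted with multiplicity. At weak coupling it has more, and $\B$ is not isomorphic to any of these free models.

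\paragraph{Approximation of the spectrum.}
Let $\lambda$ belong to the spectrum of $\mathsf M^2$. Then $(1,\lambda)$ is in the joint spectrum of $(P,Q)$. For bounded continuous functions $f_1,f_2$, Proposition \ref{pr:limit} shows that $f_1(P_\eps)f_2(Q_\eps)$ converges strongly to $f_1(P)f_2(Q)$. Hence $(1,\lambda)$ is a limit of joint eigenvalues of $(P_\eps,Q_\eps)$. These have the form $(K/N_\eps,N_\eps\nu)$, where $\nu$ is an eigenvalue of $D$ on $V_K^G$. Consequently, every point of the squared mass spectrum is a limit of eigenvalues of the finite matrices $KD|_{V_K^G}$ along a sequence $K\to\infty$.

{\small
\begin{thebibliography}{CKLW18}

\bibitem[BT13]{BT13} M.~Bischoff and Y.~Tanimoto. Construction of wedge-local nets of observables through Longo-Witten endomorphisms. II. \emph{Comm. Math. Phys.} 317 (2013), 667--695.

\bibitem[Bor92]{Borchers92} H.-J.~Borchers. The CPT-theorem in two-dimensional theories of local observables. \emph{Comm. Math. Phys.} 143 (1992), 315--332.

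\bibitem[BFS81]{BFS81} D.~Brydges, J.~Fr\"ohlich and E.~Seiler. On the construction of quantized gauge fields. III. \emph{Comm. Math. Phys.} 79 (1981), 353--399.

\bibitem[BDL07]{BDL07} D.~Buchholz, C.~D'Antoni and R.~Longo. Nuclearity and thermal states in conformal field theory. \emph{Comm. Math. Phys.} 270 (2007), 267--293.

\bibitem[CGH25]{CGH} S.~Carpi, T.~Gaudio and R.~Hillier. From vertex operator superalgebras to graded-local conformal nets and back. \emph{Rev. Math. Phys.} (2025), 2550026.

\bibitem[CKLW18]{CKLW18} S.~Carpi, Y.~Kawahigashi, R.~Longo and M.~Weiner. From vertex operator algebras to conformal nets and back. \emph{Mem. Amer. Math. Soc.} 254 (2018), no.~1213.

\bibitem[CTW22]{CTW} S.~Carpi, Y.~Tanimoto and M.~Weiner. Local energy bounds and strong locality in chiral CFT. \emph{Comm. Math. Phys.} 390 (2022), 169--192.

\bibitem[Cho74]{Choi74} M.-D.~Choi. A Schwarz inequality for positive linear maps on $C^*$-algebras. \emph{Illinois J. Math.} 18 (1974), 565--574.

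\bibitem[Cip97]{Cipriani97} F.~Cipriani. Dirichlet forms and Markovian semigroups on standard forms of von Neumann algebras. \emph{J. Funct. Anal.} 147 (1997), 259--300.

\bibitem[DK93]{DK93} S.~Dalley and I.~R.~Klebanov. String spectrum of $(1+1)$-dimensional large-$N$ QCD with adjoint matter. \emph{Phys. Rev. D} 47 (1993), 2517--2527.

\bibitem[Dav96]{Davidson96} D.~R.~Davidson. Endomorphism semigroups and lightlike translations. \emph{Lett. Math. Phys.} 38 (1996), 77--90.

\bibitem[DGY23]{DGY23} D.~Delmastro, J.~Gomis and M.~Yu. Infrared phases of 2d QCD. \emph{J. High Energy Phys.} 02 (2023), 157.

\bibitem[Dri89]{Driver89} B.~K.~Driver. YM$_2$: continuum expectations, lattice convergence, and lassos. \emph{Comm. Math. Phys.} 123 (1989), 575--616.

\bibitem[FS76]{FS76} J.~Fr\"ohlich and E.~Seiler. The massive Thirring-Schwinger model (QED$_2$): convergence of perturbation theory and particle structure. \emph{Helv. Phys. Acta} 49 (1976), 889--924.

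\bibitem[GK96]{GK96} L.~Ge and R.~Kadison. On tensor products of von Neumann algebras. \emph{Invent. Math.} 123 (1996), 453--466.

\bibitem[GKO86]{GKO86} P.~Goddard, A.~Kent and D.~Olive. Unitary representations of the Virasoro and super-Virasoro algebras. \emph{Comm. Math. Phys.} 103 (1986), 105--119.

\bibitem[GNO85]{GNO85} P.~Goddard, W.~Nahm and D.~Olive. Symmetric spaces, Sugawara's energy momentum tensor in two dimensions and free fermions. \emph{Phys. Lett. B} 160 (1985), 111--116.

\bibitem[GLW98]{GLW98} D.~Guido, R.~Longo and H.-W.~Wiesbrock. Extensions of conformal nets and superselection structures. \emph{Comm. Math. Phys.} 192 (1998), 217--244.

\bibitem[tH74]{tHooft74} G.~'t~Hooft. A two-dimensional model for mesons. \emph{Nuclear Phys. B} 75 (1974), 461--470.

\bibitem[HBP90]{HBP90} K.~Hornbostel, S.~J.~Brodsky and H.-C.~Pauli. Light-cone-quantized QCD in $1+1$ dimensions. \emph{Phys. Rev. D} 41 (1990), 3814--3821.

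\bibitem[KR87]{KR87} V.~G.~Kac and A.~K.~Raina. \emph{Bombay lectures on highest weight representations of infinite dimensional Lie algebras}. World Scientific, 1987.

\bibitem[Kat78]{Kato78} T.~Kato. Trotter's product formula for an arbitrary pair of self-adjoint contraction semigroups. In \emph{Topics in functional analysis}, Academic Press, 1978, 185--195.

\bibitem[KM78]{KM78} T.~Kato and K.~Masuda. Trotter's product formula for nonlinear semigroups generated by the subdifferentials of convex functionals. \emph{J. Math. Soc. Japan} 30 (1978), 169--178.

\bibitem[KK87]{KK87} S.~Klimek and W.~Kondracki. A construction of two-dimensional quantum chromodynamics. \emph{Comm. Math. Phys.} 113 (1987), 389--402.

\bibitem[KS95]{KS95} D.~Kutasov and A.~Schwimmer. Universality in two-dimensional gauge theory. \emph{Nuclear Phys. B} 442 (1995), 447--460.

\bibitem[LW11]{LW11} R.~Longo and E.~Witten. An algebraic construction of boundary quantum field theory. \emph{Comm. Math. Phys.} 303 (2011), 213--232.

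\bibitem[LS71]{LS71} J.~H.~Lowenstein and J.~A.~Swieca. Quantum electrodynamics in two dimensions. \emph{Ann. Physics} 68 (1971), 172--195.

\bibitem[PB85]{PB85} H.-C.~Pauli and S.~J.~Brodsky. Solving field theory in one space and one time dimension. \emph{Phys. Rev. D} 32 (1985), 1993--2000.

\bibitem[Sei82]{Seiler82} E.~Seiler. \emph{Gauge theories as a problem of constructive quantum field theory and statistical mechanics}. Lecture Notes in Physics 159, Springer, 1982.

\bibitem[Sim78]{Simon78} B.~Simon. A canonical decomposition for quadratic forms with applications to monotone convergence theorems. \emph{J. Funct. Anal.} 28 (1978), 377--385.

\bibitem[Xu05]{Xu05} F.~Xu. Strong additivity and conformal nets. \emph{Pacific J. Math.} 221 (2005), 167--199.

\end{thebibliography}
}

\end{document}
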